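\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\k{\Bbbk}
\def\D{\Delta}
\def\e{\varepsilon}
\def\u{\mathbf{u}}
\def\g{\mathfrak{g}}
\def\B{\mathcal{B}}
\def\G{\mathcal{G}}
\def\id{\operatorname{id}}
\def\Hom{\operatorname{Hom}}
\def\End{\operatorname{End}}
\def\Rep{\operatorname{Rep}}
\def\Sing{\operatorname{Sing}}
\def\Tr{\operatorname{Tr}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\begin{document}
\title[A rigidity theorem for finite quantum groups]{Frobenius-Lusztig kernels and a rigidity theorem for finite quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

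\begin{abstract}
Let $H$ be a finite dimensional quasitriangular Hopf algebra whose representations are generated by a module of dimension $d$. Suppose that every prime dividing $\dim H$ exceeds $\max(7,2^{d-1})$. With no assumption on the coradical, we prove that a twist of $H$ is an extension of a group algebra by a tensor product of Frobenius-Lusztig kernels and an abelian group algebra. The same holds for quasi-Hopf algebras whose reassociator lies in a semisimple quasi-Hopf subalgebra.
\end{abstract}
\maketitle

\section{Introduction}

By a theorem of Drinfeld \cite{D2}, a quasitriangular quasi-Hopf deformation of the enveloping algebra of a simple Lie algebra $\g$ is the quantum group $U_h(\g)$, up to a twist and a change of parameter. Liu \cite{Liu} and Liu, Van Oystaeyen and Zhang \cite{LVZ} asked what remains of this in finite dimension, where the place of $U_h(\g)$ is taken by the Frobenius-Lusztig kernel $\u_q(\g)$. They constructed quasi-Hopf analogues $\operatorname{Q}\u_q(\g)$ for $q$ of order $n^2$. Some of these are not twist equivalent to any Hopf algebra. On the other hand, one only recovers $\u_q(\g)$ when $n$ is prime to $6$ and to the determinant of the Cartan matrix \cite{EG3}. This suggests that finite quantum groups are rigid away from small primes. But a finite dimensional Hopf algebra has no classical limit, and no Lie algebra is given with it. So the basic question is whether Lie theory is forced on us at all.

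The general classification theorems known so far assume part of the structure in advance. Andruskiewitsch and Schneider \cite{AS} showed that pointed Hopf algebras over abelian groups of order prime to $210$ are variations of Frobenius-Lusztig kernels. Angiono \cite{An} treated basic quasi-Hopf algebras over cyclic groups of such order. In both cases the Cartan part is supplied by the hypothesis. For triangular Hopf algebras \cite{EG2}, the hypothesis supplies a supergroup. Without such assumptions, the known results concern dimensions of a special form, such as $pq$ \cite{ZLY} or square-free \cite{BYZ}, or else Hopf algebras with a simple comodule of dimension $2$ \cite{NR,St,Na}. These last results, in which $SL_2$ appears, are the closest to ours. The quotients of a given quantized function algebra were classified in \cite{AG}.

Group theory suggests a different kind of hypothesis. In the theorems of Jordan, Nori \cite{No} and Larsen-Pink \cite{LP}, one bounds only the dimension of a faithful representation. Accordingly, we define the \emph{degree} of a Hopf algebra $H$ to be the least dimension of a module $X$ such that $H$ acts faithfully on $\bigoplus_n X^{\otimes n}$. For example, the degree of $\u_q(\mathfrak{sl}_n)$ is at most $n$, however large the order of $q$ is.

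Our main result is Theorem \ref{main}. \emph{Let $H$ be a finite dimensional quasitriangular Hopf algebra of degree $d$, and suppose that all prime divisors of $\dim H$ exceed $\max(7,2^{d-1})$. Then there are a twist $J$, simple Lie algebras $\g_i$, a finite abelian group $C$, a finite group $\Gamma$ and an exact sequence}
$$\k\longrightarrow \u_{q_1}(\g_1)\otimes\cdots\otimes \u_{q_s}(\g_s)\otimes \k C\longrightarrow H^J\longrightarrow \k\Gamma\longrightarrow \k ,$$
\emph{such that the $R$-matrix of $H^J$ is the standard $R$-matrix of the subalgebra. If $H$ is factorizable, then $\Gamma=1$.} Thus the Cartan part, the root system and the triangular decomposition are all conclusions. To our knowledge, no earlier characterization of the Frobenius-Lusztig kernels of all types avoids assuming some of this structure.

Theorem \ref{quasi} extends the result to quasi-Hopf algebras whose reassociator lies in a semisimple quasi-Hopf subalgebra. This class contains all $\operatorname{Q}\u_q(\g)$. Within it we obtain a finite form of Drinfeld's theorem: an essentially new quasi-quantum group must involve a prime which is small compared with its degree.

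The proof has two main steps. First, the symmetries of the $R$-matrix on $X$ are cut out by equations with small coefficients, so a group-like element of large order lies in a torus. This is the rectification principle of additive number theory \cite{BLR,Lev}, and it gives a grading. Second, a graded $R$-matrix can be twisted so that its first leg has nonnegative degree. The twist is modelled on the fusion operators of Etingof and Varchenko \cite{EV,EN}. Those operators require a triangular decomposition, which we do not yet have, and we use Skryabin's freeness theorem \cite{Sk} instead. When the torus is as large as possible, the degree zero part of the $R$-matrix comes from an abelian group, and \cite{AS} applies.

Section 2 fixes terminology and lists the results that we quote. Sections 3 and 4 contain the two steps above; they need no assumption on primes. The classification is proved in Section 5. Section 6 deals with quasi-Hopf algebras and ends with the cases that remain open.

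The base field $\k$ is algebraically closed of characteristic $0$, and all algebras and modules under study are finite dimensional. Our general references are \cite{Mo} for Hopf algebras and \cite{EGNO} for tensor categories.

\section{Preliminaries}

\subsection{Twists and reductions.}
Let $(H,R)$ be a quasitriangular Hopf algebra. The braiding $c$ of $\Rep H$ is the action of $R$ followed by the flip. A \emph{twist} is an invertible $J\in H\otimes H$ such that
$$(\D\otimes\id)(J)(J\otimes 1)=(\id\otimes\D)(J)(1\otimes J),\qquad (\e\otimes\id)(J)=(\id\otimes\e)(J)=1.$$
The algebra $H$ with $\D^J=J^{-1}\D(-)J$ and $R^J=J_{21}^{-1}RJ$ is a quasitriangular Hopf algebra $H^J$.

Let $H_+=\{(\id\otimes f)(R)\mid f\in H^*\}$ and $H_-=\{(f\otimes\id)(R)\mid f\in H^*\}$ be the spans of the first and second legs of $R$. Let $H_R$ be the subalgebra that they generate. One calls $H$ \emph{minimal} if $H=H_R$, and \emph{factorizable} if the second legs of $R_{21}R$ span $H$. Factorizability is preserved by twisting and implies minimality.

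\begin{definition}
(1) An $H$-module $X$ is \emph{inner faithful} if $H$ acts faithfully on $\bigoplus_{n\ge0}X^{\otimes n}$. The \emph{degree} of $H$ is the least dimension of a nonzero inner faithful module.

(2) A \emph{reduction} of $H$ is a Hopf subalgebra $H'$ of a twist $H^J$ such that $R^J\in H'\otimes H'$. It is equipped with the $R$-matrix $R^J$.
\end{definition}

A reduction of a reduction is again a reduction. Twisting does not change the isomorphism class of $X^{\otimes n}$, so an inner faithful module remains inner faithful over every reduction.

\subsection{Frobenius-Lusztig kernels.}
For a finite abelian group $G$ and $\lambda\in\widehat G$, let $1_\lambda\in\k G$ be the corresponding primitive idempotent. For a bicharacter $b$ of $\widehat G$, put $R_b=\sum_{\lambda,\mu}b(\lambda,\mu)1_\lambda\otimes1_\mu$.

Let $\g$ be a simple Lie algebra with symmetrized Cartan matrix $(d_ia_{ij})$. Let $q$ be a root of unity whose order $l>1$ is odd and prime to $\det(d_ia_{ij})$. The Frobenius-Lusztig kernel $\u_q(\g)$ \cite{Lu} has dimension $l^{\dim\g}$ and generators $E_i,F_i,K_i$, with $K_i^l=1$ and $\D(E_i)=E_i\otimes K_i+1\otimes E_i$. It is the quotient of the Drinfeld double of its Borel subalgebra $\langle E_i,K_i\rangle$ in which the character $K_j\mapsto q^{d_ia_{ij}}$ is identified with $K_i$. This gives its standard $R$-matrix, which is factorizable \cite{Ly}.

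\begin{definition}
A quasitriangular Hopf algebra is \emph{standard} if it is isomorphic to
$$\u_{q_1}(\g_1)\otimes\cdots\otimes\u_{q_s}(\g_s)\otimes(\k C,R_b),\qquad s\ge0,$$
where $C$ is an abelian group of odd order and $b$ is a nondegenerate symmetric bicharacter of $\widehat C$.
\end{definition}

A standard Hopf algebra is factorizable and pointed. If $G$ is its group of group-like elements, then the first term of its coradical filtration is spanned by $G$ and the sets $E_iG$ and $F_iG$; see \cite{AS}.

\subsection{Results used below.}
\begin{enumerate}
\item[(F1)] The dimension of a Hopf subalgebra or Hopf quotient of $H$ divides $\dim H$ (Nichols-Zoeller; see \cite{Mo}). The same holds for quasi-Hopf subalgebras \cite{EO}.
\item[(F2)] A Hopf algebra with $\Tr(S^2)\neq0$ is semisimple \cite{LR}.
\item[(F3)] In a quasitriangular Hopf algebra, $S^4$ is conjugation by a group-like element \cite{D1}. The spaces $H_\pm$ and $H_R$ are Hopf subalgebras. The map $f\mapsto(f\otimes\id)(R)$ is an isomorphism $H_+^{*\,\mathrm{cop}}\to H_-$, and it extends to a surjection $D(H_+)\to H_R$ of quasitriangular Hopf algebras \cite{Ra}.
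\item[(F4)] The dimension of a simple module over a semisimple quasitriangular Hopf or quasi-Hopf algebra divides the dimension of the algebra \cite{EG1}, \cite[Thm.~2.11]{ENO}.
\item[(F5)] A one-sided coideal subalgebra $O$ of a finite dimensional Hopf algebra is a Frobenius algebra, and all relative Hopf modules over $O$ are free \cite[Thm.~6.1]{Sk}.
\item[(F6)] Let $U$ be a pointed Hopf algebra whose group $G$ is abelian, with all prime divisors of $|G|$ greater than $7$. Then $U$ is one of the Hopf algebras $u(\mathcal D,\lambda,\mu)$ of \cite[Thm.~0.1]{AS}. That is, $U$ is generated by $G$ and elements $x_i$ with
$$\D(x_i)=g_i\otimes x_i+x_i\otimes1,\qquad gx_ig^{-1}=\chi_i(g)x_i .$$
Here $\chi_i(g_i)\ne1$ and $\chi_j(g_i)\chi_i(g_j)=\chi_i(g_i)^{a_{ij}}$ for a Cartan matrix $(a_{ij})$ of finite type. The remaining relations are the Serre relations, the linking relations and the root vector relations. Those of the last two kinds equate a polynomial in the $x_i$ without constant term to an element of $\k G$.
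\item[(F7)] An algebra in a finite tensor category is exact if and only if it has no nonzero nilpotent ideal \cite{CSZ}. This is needed only in Section 6.
\end{enumerate}

\section{Symmetries of the $R$-matrix}

Let $(H,R)$ be a quasitriangular Hopf algebra with an inner faithful module $X$ of dimension $d$. Write $R_X$ for the action of $R$ on $X\otimes X$, and consider the algebraic group
$$\G(H)=\{t\in GL(X)\mid (t\otimes t)R_X=R_X(t\otimes t)\}.$$
Every group-like element of $H$ acts on $X$ by an element of $\G(H)$.

We say that $(H,R)$ is \emph{graded} by an abelian group $\Lambda$ if $H=\bigoplus_{a\in\Lambda}H_a$, all structure maps preserve degrees, and $R\in\bigoplus_aH_a\otimes H_{-a}$.

\begin{lemma}\label{grading}
Suppose that $H$ is minimal, and let $T\subset\G(H)$ be a torus with character group $\Lambda$. Then $(H,R)$ has a $\Lambda$-grading for which $X$, graded by the weights of $T$, is a graded module.
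\end{lemma}

\begin{proof}
Let $\rho_n$ be the representation of $H$ on $X^{\otimes n}$. The $\rho_n$ embed $H$ in $E=\prod_n\End(X^{\otimes n})$. An element $t\in T$ acts on $E$ by conjugation with $(t^{\otimes n})_n$.

By the hexagon axioms, $(\rho_m\otimes\rho_n)(R)$ is a product of copies of $R_X$, so it commutes with $t^{\otimes(m+n)}$. Thus $t$ fixes $R\in E\otimes E$. It therefore preserves $H_+$ and $H_-$, and hence $H$. Since $(\rho_m\otimes\rho_n)\D=\rho_{m+n}$ and $\rho_0=\e$, it acts by a Hopf automorphism. The action of $T$ on $H$ is algebraic, because finitely many $\rho_n$ already embed $H$. Its weight spaces give the grading.
\end{proof}

The next lemma is a form of the rectification principle; compare \cite{BLR,Lev}.

\begin{lemma}\label{rect}
Let $T\subset\G(H)$ be a torus, and let $g\in\G(H)$ be an element of finite order commuting with $T$. Then $T$ and $g^m$ lie in a common torus of $\G(H)$ for some $m$ with $1\le m\le2^{d-1}$.
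\end{lemma}

\begin{proof}
Let $X_1,\dots,X_r$ be the joint eigenspaces of $T$ and $g$, so that $r\le d$. Let $Z\subset\G(H)$ consist of the elements acting on each $X_i$ by a scalar $t_i$. It contains $T$ and $g$. Inside $(\k^*)^r$ it is defined by one equation $t_it_j=t_{i'}t_{j'}$ for each nonzero block $X_i\otimes X_j\to X_{i'}\otimes X_{j'}$ of $R_X$. So its character group is $\mathbb Z^r/N$, where $N$ is spanned by vectors
$$(e_i-e_{i'})+(e_j-e_{j'}).$$
Their coordinates sum to zero, so $N$ has rank $s\le r-1$.

The number $m$ of components of $Z$ is the order of the torsion subgroup of $\mathbb Z^r/N$. It divides every $s\times s$ minor of the matrix with these vectors as rows, and one such minor is nonzero. Expand it by linearity in the rows. We get $2^s$ determinants, in each of which every row has at most one entry $1$, at most one entry $-1$, and no other nonzero entry. Such a determinant is $0$ or $\pm1$. Hence $m\le2^s\le2^{d-1}$. The identity component of $Z$ is a torus containing $T$ and $g^m$.
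\end{proof}

\section{Twisting a graded $R$-matrix}

In this section, $(H,R)$ is graded by a totally ordered free abelian group $\Lambda$ of finite rank. We call $R$ \emph{positive} if $R\in\bigoplus_{a\ge0}H_a\otimes H_{-a}$. Our aim is to make $R$ positive by a twist.

Let $\B$ be the braided category of graded $H$-modules and degree preserving maps. Write $M\le a$ if $M_{a'}=0$ for all $a'>a$. Let $M^{\le a}$ be the largest graded submodule of $M$ which is $\le a$. Put
$$\Sing M=\{v\in M\mid H_{>0}v=0\}.$$
A vector $v$ of degree $a$ lies in $\Sing M$ exactly when $Hv\le a$. Hence
\begin{equation}\label{sing}
(\Sing M)_a=(M^{\le a})_a,\qquad \Sing M\otimes\Sing N\subset\Sing(M\otimes N).
\end{equation}

Consider the algebra $A=H_0/(H_0\cap HH_{>0})$. If $M\le0$, then $M_0$ is an $A$-module. Every $A$-module $U$ arises in this way, from $M=(H/HH_{>0})\otimes_{H_0}U$. For $M,N\le0$ we have $(M\otimes N)_0=M_0\otimes N_0$, and $H_0$ acts on this space through the component of $\D$ in $H_0\otimes H_0$. Taking $M_0=N_0=A$, we see that this component makes $A$ a bialgebra.

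\begin{lemma}\label{levi}
The bialgebra $A$ is a Hopf algebra. In particular, for every nonzero $A$-module $U$ there are an $A$-module $U'$ and a nonzero morphism $U\otimes U'\to\k$.
\end{lemma}

\begin{proof}
Let $K\subset H^*$ be the annihilator of the left ideal $HH_{>0}$. It is a left coideal. It is spanned by the matrix coefficients $h\mapsto\varphi(hv)$ with $v\in\Sing M$ and $M\in\B$, so it is a subalgebra by \eqref{sing}. By (F5), $K$ is self-injective. The elements of $K$ vanish on $H_{>0}$, so restriction to $H_0$ is an algebra map $K\to A^*$.

Take $M\le0$ with $M_0=A$. Choose a homogeneous basis $v_1,\dots,v_n$ of $M$ whose first $r$ vectors span $M_0$. Write $hv_j=\sum_ix_{ij}(h)v_i$. The matrix $(x_{ij})$ is invertible over $H^*$, and the matrix $x'$ formed by its first $r$ columns has entries in $K$. So $x'$ defines an injective map $K^r\to K^n$ of right $K$-modules. By self-injectivity this map splits, that is, $x'$ has a left inverse over $K$.

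Now restrict to $H_0$. The last $n-r$ rows of $x'$ become zero for degree reasons. Hence the matrix of coefficients of the $A$-module $M_0$ has a left inverse over $A^*$, and is invertible. Since $M_0$ is faithful, the canonical element of $A\otimes A^*$ is invertible. This means that $A$ has an antipode. For $U'$ we take the appropriate dual of $U$.
\end{proof}

Next we introduce a substitute for the dual Verma module of weight zero:
$$O=\{f\in H^*\mid f(zh)=\e(z)f(h)\text{ for all }z\in H_{\le0},\ h\in H\}.$$
It is an $H$-module by $(hf)(h')=f(h'h)$. It is graded, a functional supported on $H_{-a}$ having degree $a$. Putting $h=1$ in the definition shows that $O\le0$ and $O_0=\k\e$. Since $O$ is coinduced from $H_{\le0}$, restriction to degree zero gives
\begin{equation}\label{univ}
\Hom_{\B}(M,O)\cong\Hom_A(M_0,\k)\qquad\text{for all }M\le0 .
\end{equation}

\begin{lemma}\label{free}
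The object $O$ is an algebra in $\B$. Let $M$ be a right $O$-module in $\B$, and put $\overline M=M/MO_{<0}$. Then every graded section $\overline M\to M$ induces a bijection $\overline M\otimes O\to M$.
\end{lemma}

\begin{proof}
Let $z\in H_{\le0}$. Each homogeneous term of $\D(z)$ has a factor of negative degree, unless it lies in $H_0\otimes H_0$. It follows that $O$ is a subalgebra of $H^*$. As an $H$-submodule, it is a right coideal. So $M$ is a relative Hopf module, and it is free over $O$ by (F5). The last assertion follows, because $O_{<0}$ is a nilpotent ideal of codimension one.
\end{proof}

In particular, the functor $M\mapsto\overline M$ is exact. The next lemma gives it a canonical section.

\begin{lemma}\label{section}
For every right $O$-module $M$ in $\B$, the projection $\Sing M\to\overline M$ is bijective.
\end{lemma}

\begin{proof}
\textbf{Claim:} \emph{If $M\neq0$ and $a$ is the least degree occurring in $\overline M$, then $M^{\le a}\ne0$.}

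\emph{Proof of the claim.} Let $M^\vee=\Hom_O(M,O)\subset O\otimes M^*$. This is a left $O$-module in $\B$. By Lemma \ref{free}, it is free on $\overline M{}^*$. So $M^\vee\le-a$ and $(M^\vee)_{-a}\ne0$. Moreover, $M$ is the $O$-dual of $M^\vee$. Thus, for $Y\in\B$, morphisms $Y\to M$ correspond bijectively to left $O$-linear morphisms $M^\vee\otimes Y\to O$ in $\B$.

By Lemma \ref{levi}, there are $Y\le a$ and a nonzero $A$-linear map $(M^\vee)_{-a}\otimes Y_a\to\k$. By \eqref{univ}, it extends to a nonzero morphism $\psi:M^\vee\otimes Y\to O$. This morphism is left $O$-linear. Indeed, the two morphisms $O\otimes M^\vee\otimes Y\to O$ to be compared agree in degree zero, so they are equal by \eqref{univ}. We obtain a nonzero morphism $Y\to M$, whose image lies in $M^{\le a}$. This proves the claim.

Now let $a$ be arbitrary. Since $O\le0$, the subobject $M^{\le a}$ is an $O$-submodule, and $\overline{M^{\le a}}$ lives in degrees $\le a$. The quotient $N=M/M^{\le a}$ satisfies $N^{\le a}=0$. By the claim, $\overline N$ lives in degrees $>a$. Exactness now gives $(\overline{M^{\le a}})_a=\overline M_a$. The left side is $(M^{\le a})_a$, which equals $(\Sing M)_a$ by \eqref{sing}.
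\end{proof}

\begin{proposition}\label{twist}
There is a twist $J\in\bigoplus_aH_a\otimes H_{-a}$ such that $R^J$ is positive.
\end{proposition}

\begin{proof}
We construct $J$ with $R^J\in H_{\le0}\otimes H$. The proposition follows by applying this to the opposite order on $\Lambda$.

For $V\in\B$, apply Lemma \ref{section} to $V\otimes O$. We get a degree preserving bijection
$$s_V:V\longrightarrow\Sing(V\otimes O).$$
It is natural for homogeneous $H$-linear maps of any degree. By Lemma \ref{free}, $V\otimes O$ is a free right $O$-module on $s_V(V)$.

Let $\mu$ be the product of $O$. The morphism
$$\ell_W=(\id\otimes\mu)(c_{O,W}\otimes\id):O\otimes W\otimes O\longrightarrow W\otimes O$$
makes $W\otimes O$ a left $O$-module. Put
$$m_{V,W}=\id_V\otimes\ell_W:(V\otimes O)\otimes(W\otimes O)\longrightarrow V\otimes W\otimes O .$$
These morphisms are associative and unital, and they identify $(V\otimes O)\otimes_O(W\otimes O)$ with $V\otimes W\otimes O$. Therefore
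\begin{equation}\label{bij}
m_{V,W}:s_V(V)\otimes(W\otimes O)\longrightarrow V\otimes W\otimes O\quad\text{is bijective.}
\end{equation}

By \eqref{sing}, there is a unique linear endomorphism $J_{V,W}$ of $V\otimes W$ with
$$s_{V\otimes W}\,J_{V,W}=m_{V,W}(s_V\otimes s_W).$$
It is invertible by \eqref{bij}. By naturality, it is the action of $J=J_{H,H}(1\otimes1)$, an element of degree zero. The associativity of $m$ gives
$$J_{V\otimes W,Z}(J_{V,W}\otimes\id)=J_{V,W\otimes Z}(\id\otimes J_{W,Z}),$$
and $J_{\k,V}=J_{V,\k}=\id$. So $J$ is a twist.

It remains to examine the new braiding $c^J=J_{W,V}^{-1}c_{V,W}J_{V,W}$. Fix $a$, and put $M=V\otimes O$ and $M'=M^{\le a}$. Since $O\le0$, the submodule $M'$ is stable under both the left and the right action of $O$. By the hexagon axiom, $(c_{V,W}\otimes\id)m_{V,W}$ is the composite
$$M\otimes W\otimes O\xrightarrow{c_{M,W}\otimes\id}W\otimes M\otimes O\longrightarrow W\otimes M,$$
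where the second arrow is the right action. So it maps $M'\otimes W\otimes O$ into $W\otimes M'$. Let $v\in V_a$ and $w\in W$. Then $s_V(v)\in M'$, and hence
$$m_{W,V}(s_W\otimes s_V)\,c^J(v\otimes w)=(c_{V,W}\otimes\id)\,m_{V,W}\bigl(s_V(v)\otimes s_W(w)\bigr)\in W\otimes M'.$$
By \eqref{bij}, $m_{W,V}$ maps $s_W(W)\otimes M$ bijectively to $W\otimes M$. It maps $s_W(W)\otimes M'$ into $W\otimes M'$, and onto it by counting dimensions. It follows that $(\id\otimes s_V)c^J(v\otimes w)\in W\otimes M'$. Since $s_V$ is injective and preserves degrees, $c^J(v\otimes w)$ lies in $W\otimes\bigoplus_{a'\le a}V_{a'}$. Taking $V=W=H$ and $v=w=1$, we obtain $R^J\in H_{\le0}\otimes H$.
\end{proof}

When $R$ is positive, we write $R_0$ for its component in $H_0\otimes H_0$, and $L$ for the subalgebra generated by the legs of $R_0$.

\begin{lemma}\label{core}
Suppose that $R$ is positive. Then $(L,R_0)$ is a quasitriangular Hopf algebra, and $L$ is a Hopf subalgebra of $H$ contained in $H_0$. The span $L_+$ of the first legs of $R_0$ is a Hopf subalgebra containing the coradical of $H_+$. The projection $\pi:H_+\to L_+$ to degree zero is a Hopf map.
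\end{lemma}

\begin{proof}
The Hopf subalgebras $H_+\subset H_{\ge0}$ and $H_-\subset H_{\le0}$ are graded. So their degree zero parts $L_\pm$ are Hopf subalgebras, and $\pi$ is a Hopf map. These parts are spanned by the legs of $R_0$, and they generate $L$. The annihilator of $L_+$ in $H_+^*$ is a nilpotent ideal, so $L_+$ contains the coradical. Finally, take the axioms for $R$ and keep the terms in which every tensor factor has degree zero. By positivity, these are the axioms for $R_0$.
\end{proof}

\section{The classification}

We first combine the two preceding sections. There is still no condition on primes.

\begin{theorem}\label{general}
A quasitriangular Hopf algebra $H$ of degree $d$ has a minimal reduction $H'$ with the following properties.
\begin{enumerate}
\item $H'$ is graded by a totally ordered free abelian group of finite rank, and its $R$-matrix is positive.
\item For every group-like $g\in H'$, some power $g^m$ with $1\le m\le2^{d-1}$ commutes with $H'_0$.
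\end{enumerate}
\end{theorem}

\begin{proof}
Fix an inner faithful module $X$ of dimension $d$. Among all reductions $H''$ of $H$ and all tori $T\subset\G(H'')$, choose a pair with $\dim T$ maximal. Passing to the subalgebra generated by the legs of the $R$-matrix does not change $\G(H'')$, so we may take $H''$ minimal.

By Lemma \ref{grading}, $H''$ and $X$ are graded by the character group of $T$, which we order lexicographically. Take $J$ as in Proposition \ref{twist}. Let $H'$ be the subalgebra of $(H'')^J$ generated by the legs of the twisted $R$-matrix. It is a graded minimal reduction of $H$, and (1) holds. The module $X$ is still graded, so $T\subset\G(H')$. By our choice, $T$ is a maximal torus of $\G(H')$.

The connected group $T$ permutes the finitely many group-like elements of $H'$, so it fixes them. Thus a group-like element $g$ commutes with $T$ on $X$. By Lemma \ref{rect} and maximality, $g^m$ acts on $X$ as an element $t\in T$ for some $m\le2^{d-1}$. It acts on $X^{\otimes n}$ as $t^{\otimes n}$, which commutes with $H_0'$. Since $X$ is inner faithful, (2) follows.
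\end{proof}

From now on we use the following hypothesis on an algebra of degree $d$:
\begin{equation}\label{primes}
\text{every prime divisor of its dimension is greater than }\max(7,2^{d-1}).
\end{equation}
Such primes are greater than $d+2$. By (F1), the same bound holds for the primes dividing the dimension of any Hopf subalgebra of any reduction.

\begin{proposition}\label{cartan}
Suppose that $H$ satisfies \eqref{primes}. Then $H$ has a graded minimal reduction with positive $R$-matrix such that $L=L_+=\k G$ and $R_0=R_b$. Here $G$ is an abelian group and $b$ is a nondegenerate symmetric bicharacter of $\widehat G$.
\end{proposition}

\begin{proof}
Take $H'$ as in Theorem \ref{general}. By (F3), $S^4$ is conjugation by a group-like element $g$. Its order is prime to every $m\le2^{d-1}$, so $g$ itself commutes with $H_0'$. Hence $S^4=\id$ on $L$. As $\dim L$ is odd, the trace of the involution $S^2|_L$ is an odd integer. By (F2), $L$ is semisimple.

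The simple summands of $X|_L$ have dimension at most $d$. By (F4) and \eqref{primes}, they have dimension one. So every $X^{\otimes n}$ is a sum of one-dimensional $L$-modules, and $L$ is commutative. Being quasitriangular, it is also cocommutative. Thus $L=\k G$ for an abelian group $G$ of odd order, and $R_0=R_r$ for a bicharacter $r$.

Since $|G|$ is odd, bicharacters have unique square roots. Twist by $R_{r^{-1/2}}\in L\otimes L$. The $R$-matrix remains positive, and $r$ is replaced by the symmetric bicharacter $b(\lambda,\mu)=(r(\lambda,\mu)r(\mu,\lambda))^{1/2}$. Pass once more to the subalgebra generated by the legs. This replaces $\widehat G$ by its quotient by the radical of $b$, and gives the assertion.
\end{proof}

\begin{proposition}\label{standard}
The reduction in Proposition \ref{cartan} is standard.
\end{proposition}

\begin{proof}
Denote it by $(H,R)$. By Lemma \ref{core}, $H_+$ is pointed with group $G$, so (F6) applies to it. We have $\pi(x_i)=0$, because $\k G$ is commutative and $\chi_i\neq1$. Applying $\pi$ to the linking and root vector relations shows that their right sides vanish. Thus $H_+=u(\mathcal D,0,0)$. In particular, $H_+$ is also graded by the root lattice. Put $K_i=g_i^{-1}$ and $E_i=x_iK_i$, so that $\D(E_i)=E_i\otimes K_i+1\otimes E_i$. We have
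\begin{equation}\label{RE}
R(E_j\otimes K_j+1\otimes E_j)=(K_j\otimes E_j+E_j\otimes1)R\qquad\text{in }H_+\otimes H .
\end{equation}

\textbf{Step 1: the braiding.}
Apply $\pi\otimes\id$ to \eqref{RE}. We get $R_b(1\otimes E_j)=(K_j\otimes E_j)R_b$, which says that $\lambda(K_j)=b(\lambda,\chi_j)$ for all $\lambda\in\widehat G$. So the isomorphism $\widehat G\to G$, $\lambda\mapsto(\lambda\otimes\id)(R_b)$, sends $\chi_j$ to $K_j$.

The numbers $b_{ij}=b(\chi_i,\chi_j)=\chi_j(K_i)$ satisfy $b_{ij}=b_{ji}$ and $b_{ij}^2=b_{ii}^{a_{ij}}$, and their orders are prime to $6$. Hence $b_{ij}=1$ for $i,j$ in different components of the Dynkin diagram. On each component, $b_{ij}=q^{d_ia_{ij}}$ for a root of unity $q$ whose order $l>1$ divides $|G|$. Put $v_i=q^{d_i}$; this also has order $l$.

\textbf{Step 2: the elements $F_i$.}
Let $\xi_i\in H_+^*$ be the functional with $\xi_i(gE_i)=1$ for $g\in G$, which vanishes on the other components of the root lattice grading. Put
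$$F_i=(v_i-v_i^{-1})^{-1}(\xi_i\otimes\id)(R).$$
Since $R$ commutes with $g\otimes g$, we have $gF_ig^{-1}=\chi_i(g)^{-1}F_i$. Apply $\xi_i\otimes\id$ to \eqref{RE}, and use $\xi_i(E_ig)=\chi_i(g)^{-1}$ together with Step 1. This gives
$$E_jF_i-F_iE_j=\delta_{ij}\frac{K_i-K_i^{-1}}{v_i-v_i^{-1}} .$$
Note that $E_i\in H_{>0}$ and $F_i\in H_{<0}$, so both are nilpotent.

\textbf{Step 3: $K_i^l=1$.}
Let $Y$ be a composition factor of $X$ over the subalgebra generated by $E_i,F_i,K_i$. Choose $y\neq0$ in $Y$ with $E_iy=0$ and $K_iy=\kappa y$. Let $n$ be minimal with $F_i^ny=0$. Then $n\le d<l$, and
$$0=E_iF_i^ny=\frac{v_i^n-v_i^{-n}}{v_i-v_i^{-1}}\cdot\frac{\kappa v_i^{1-n}-\kappa^{-1}v_i^{n-1}}{v_i-v_i^{-1}}\,F_i^{n-1}y .$$
So $\kappa^2=v_i^{2n-2}$. As $\kappa$ has odd order, $\kappa^l=1$. The vectors $F_i^jy$ span $Y$, so all eigenvalues of $K_i$ on $X$ are $l$-th roots of unity. The group-like element $K_i^l$ therefore acts trivially on $X$, and it equals $1$.

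\textbf{Step 4: $l$ is prime to $\det(d_ia_{ij})$.}
Outside type $A$, this determinant has no prime divisor greater than $3$. Suppose that a component has type $A_n$, and that a prime $p$ divides both $l$ and $n+1$. The Cartan matrix has rank $n-1$ modulo $p$. By Step 1, the group $G$ then has $p$-rank at least $n-1$. But $G$ is a diagonal subgroup of $GL(X)$, so $n-1\le d$. Thus $p\le n+1\le d+2$, contrary to \eqref{primes}.

\textbf{Step 5: conclusion.}
By Steps 1, 3 and 4, the $\chi_i$ in a component of rank $n$ generate a group $(\mathbb Z/l)^n$ on which $b$ is nondegenerate. Different components are orthogonal. So $G$ is the direct product of the corresponding groups $\langle K_i\rangle$ and of $C=\bigcap_i\ker\chi_i$. Accordingly, $H_+=u(\mathcal D,0,0)$ is the tensor product of $\k C$ and the Borel subalgebras of the kernels $\u_q(\g)$ attached to the components.

The surjection $D(H_+)\to H$ of (F3) identifies each $\lambda\in\widehat G$ with $(\lambda\otimes\id)(R_b)$. By Subsection 2.2, it factors through a surjection $\u\to H$ of quasitriangular Hopf algebras, where $\u$ is standard. By (F3), this map is injective on each of the two Borel parts of $\u$. It sends $G$, the $E_iG$ and the $F_iG$ into $H_0$, $H_{>0}$ and $H_{<0}$ respectively. So it is injective on the first term of the coradical filtration, and hence injective \cite[Thm.~5.3.1]{Mo}.
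\end{proof}

\begin{theorem}\label{main}
Let $(H,R)$ be a finite dimensional quasitriangular Hopf algebra of degree $d$. Suppose that every prime divisor of $\dim H$ is greater than $\max(7,2^{d-1})$. Then there are a twist $J$ and a normal Hopf subalgebra $\u\subset H^J$ such that:
\begin{enumerate}
\item $R^J\in\u\otimes\u$, and as a quasitriangular Hopf algebra
$$(\u,R^J)\cong\u_{q_1}(\g_1)\otimes\cdots\otimes\u_{q_s}(\g_s)\otimes(\k C,R_b)$$
is standard;
\item the quotient $H^J/H^J\u^+$, where $\u^+=\u\cap\ker\e$, is the group algebra of a finite group $\Gamma$.
\end{enumerate}
Moreover, $H^J=\u$ if and only if $H$ is factorizable.
\end{theorem}

\begin{proof}
Propositions \ref{cartan} and \ref{standard} give $J$ and $\u$ satisfying (1). Since $\u$ is factorizable, it is the span of the second legs of $R^J_{21}R^J$. This element commutes with $\D^J(H)$, so the span is stable under the adjoint action of $H^J$. Thus $\u$ is normal. In the quotient, $R^J$ becomes $1\otimes1$. So the quotient is cocommutative, and it is a group algebra. The last assertion also follows from this description of $\u$.
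\end{proof}

Drinfeld doubles are factorizable, so the theorem has a consequence for Hopf algebras with no given $R$-matrix.

\begin{corollary}
Let $B$ be any finite dimensional Hopf algebra whose double has degree $d$. If all prime divisors of $\dim B$ exceed $\max(7,2^{d-1})$, then $D(B)$ is twist equivalent to a standard Hopf algebra. \qed
\end{corollary}

We can also drop the requirement that the small module be inner faithful.

\begin{corollary}
Let $H$ be a quasitriangular Hopf algebra such that the least prime divisor $p$ of $\dim H$ is greater than $7$. Let $X$ be an $H$-module with $\dim X<1+\log_2p$.
\begin{enumerate}
\item The braid group representations on the $X^{\otimes n}$ are equivalent to those given by a module over a standard Hopf algebra.
\item Suppose that $H$ acts nontrivially on $X$, and has no Hopf quotients other than $\k$ and $H$. Then $H$ is twist equivalent to $\u_q(\g)$ for a simple Lie algebra $\g$, or is a group algebra of prime dimension.
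\end{enumerate}
\end{corollary}

\begin{proof}
The annihilator of $\bigoplus_nX^{\otimes n}$ is a Hopf ideal. Applying Theorem \ref{main} to the quotient gives (1). In case (2), this ideal is zero. Twisting does not change the Hopf ideals, so either $H^J=\k\Gamma$ with $\Gamma$ simple, or $H^J$ is standard with a single nontrivial factor. In the first case $\Gamma$ is abelian by (F4), because it has a faithful representation of dimension less than $p$. A twist of an abelian group algebra is the same Hopf algebra, and (2) follows.
\end{proof}

\section{Twist equivalence}

Let $Q$ be a quasitriangular quasi-Hopf algebra with structure elements $\phi,\alpha,\beta$. Let $P\subset Q$ be a semisimple quasi-Hopf subalgebra, so that $\phi\in P^{\otimes3}$ and $\alpha,\beta\in P$. For $\operatorname{Q}\u_q(\g)$ one may take the group algebra generated by the elements $K_i$ of \cite{LVZ}. Write $\mathcal P=\Rep P$, and let $F:\Rep Q\to\mathcal P$ be the restriction functor. The degree is defined as before, and we suppress associativity constraints. The plan is to repeat Sections 3 and 4 with the fusion category $\mathcal P$ in place of vector spaces.

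A \emph{$P$-twist} is a twist $J$ of the quasi-Hopf algebra $Q$ which commutes with $\D(P)$ and leaves $\phi$ unchanged. Restriction from $Q^J$ to $P$ is then a tensor functor, so it preserves duals. We may therefore choose the antipode of $Q^J$ so that $P$ is again a quasi-Hopf subalgebra.

A \emph{$P$-reduction} is a quasi-Hopf subalgebra of such a $Q^J$ containing $P$ and the legs of $R^J$. For example, the subalgebra generated by $P$ and the legs of $R$ is one. This follows from the hexagon axioms and the identity
\begin{equation}\label{SR}
(S\otimes S)(R)=\mathbf f_{21}R\,\mathbf f^{-1},
\end{equation}
where $\mathbf f\in P\otimes P$ is Drinfeld's element \cite{D2,HN}. We call $Q$ minimal if it equals this subalgebra.

Lemmas \ref{levi} and \ref{free} used the algebra $H^*$, and they need new proofs. In the next two lemmas, $Q$ is graded as in Section 4, with $P\subset Q_0$. We define $\B$, $A$ and the module $O$ by the same formulas. As before, taking degree zero parts makes $\Rep A$ a braided monoidal category. We also write $F$ for its restriction functor to $\mathcal P$.

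\begin{lemma}\label{levi2}
For every nonzero $A$-module $U$ there are an $A$-module $U'$ and a nonzero morphism $U\otimes U'\to\k$.
\end{lemma}

\begin{proof}
The finite tensor category $\mathcal C=\Rep Q\boxtimes\mathcal P^{\mathrm{op}}$, where op reverses the tensor product, acts on $\mathcal P$ by $(Y\boxtimes V)\cdot N=FY\otimes N\otimes V$. The internal Hom from $\k$ to $N$ is
$$I(N)=\bigoplus_{V\text{ simple}}\Hom_P(Q,N\otimes V^*)\boxtimes V .$$
It is graded through $Q$, and it is exact in $N$. The object $I(\k)$ is an algebra, and $Z\otimes I(\k)\cong I(Z\cdot\k)$ as right $I(\k)$-modules for all $Z\in\mathcal C$.

Consider the subalgebra $K=I(\k)^{\le0}$. A nonzero subobject $Z$ of $I(\k)$ corresponds to a nonzero, hence surjective, map $Z\cdot\k\to\k$. Composites of such maps are surjective, so no power of $Z$ vanishes. By (F7), $K$ is exact. In particular, $\otimes_K$ is exact in each variable.

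Choose $M\le0$ with $M_0=U$. The projection $FM\to FU$ gives a surjection
$$(M\boxtimes\k)\otimes I(\k)\cong I(FM)\longrightarrow I(FU)\cong(\k\boxtimes FU)\otimes I(\k).$$
Tensoring with $\k\boxtimes FU$ commutes with $(-)^{\le0}$. So this surjection restricts to a map of right $K$-modules
$$\theta:(M\boxtimes\k)\otimes K\longrightarrow(\k\boxtimes FU)\otimes K,$$
and it is recovered from $\theta$ by applying $-\otimes_KI(\k)$. By exactness, $\operatorname{coker}\theta$ embeds in $(\operatorname{coker}\theta)\otimes_KI(\k)=0$. Thus $\theta$ is onto. In degree zero, both sides have dimension $\dim U\dim K_0$, so $\theta$ is bijective there.

Let $I_A=\Hom_P(A,-)$ be the right adjoint of $F:\Rep A\to\mathcal P$. The degree zero part of $\theta$ is the direct sum, over simple $N=V^*$, of the canonical maps
$$U\otimes I_A(N)\longrightarrow I_A(FU\otimes N).$$
So these maps are isomorphisms for all $N$. Let $E$ be the left adjoint of the exact functor $U\otimes-$ on $\Rep A$. Passing to left adjoints, we find that the unit $W\to U\otimes E(W)$ induces an isomorphism $(FU)^*\otimes FW\to FE(W)$ for every $W$. Under these isomorphisms, the canonical morphism $E(W)\to E(\k)\otimes W$ becomes the identity of $(FU)^*\otimes FW$. Hence it is invertible. The counit $E(U)\to\k$ now gives a nonzero morphism $E(\k)\otimes U\to\k$. Take $U'=E(\k)$ and compose with the braiding.
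\end{proof}

\begin{lemma}\label{free2}
Lemma \ref{free} holds for $Q$, with $P$-linear sections.
\end{lemma}

\begin{proof}
Formula \eqref{univ} involves only the algebra structure of $Q$, so it remains true. It gives a unique associative unital product on $O$ extending that of $O_0=\k$.

Every nonzero graded submodule of $O$ contains a functional $f$ with $f(1)\neq0$, and so it contains the unit $\e$. The largest nilpotent ideal of $O$ is graded, and hence zero. By (F7), $O$ is exact in $\Rep Q$.

Let $M$ be a right $O$-module, and let $\Pi$ be the projective cover of $\k$ in $\Rep Q$. Then $\Pi\otimes M$ is a direct summand of a free module $Y\otimes O$. Since $\mathcal P$ is semisimple, $\k$ is a direct summand of $F\Pi$. So $FM$ is a projective $FO$-module in $\mathcal P$. A section of $M\to\overline M$ gives a map $\overline M\otimes FO\to FM$, which is onto because $O_{<0}$ is nilpotent. This map splits. Its kernel $N$ therefore satisfies $N=NO_{<0}$, and so $N=0$.
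\end{proof}

\begin{theorem}\label{quasi}
Let $Q$ be a finite dimensional quasitriangular quasi-Hopf algebra of degree $d$ whose reassociator lies in a semisimple quasi-Hopf subalgebra $P$. Suppose that every prime divisor of $\dim Q$ is greater than $\max(7,2^{d-1})$. Then $Q$ is twist equivalent to a Hopf algebra, and hence to one of the Hopf algebras $H^J$ of Theorem \ref{main}.
\end{theorem}

\begin{proof}
Let $X$ be inner faithful of dimension $d$. Let $\G(Q)$ be the group of $P$-linear automorphisms $t$ of $X$ such that $t\otimes t$ commutes with $R_X$. The operators $t^{\otimes n}$ commute with $P$ and with all associativity constraints. So the proofs of Lemmas \ref{grading} and \ref{rect} apply, and the resulting gradings have $P$ in degree zero.

The proofs of Lemma \ref{section} and Proposition \ref{twist} use only \eqref{sing}, \eqref{univ}, the second assertion of Lemma \ref{levi}, and Lemma \ref{free}. All maps in them are $P$-linear. By Lemmas \ref{levi2} and \ref{free2}, they are valid in graded objects of $\mathcal P$, and they produce a $P$-twist.

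We now argue as in Theorem \ref{general}, using $P$-reductions. It is enough to prove the theorem for a $P$-reduction. So we may assume that $Q$ is graded, that $R$ is positive, and that every group-like element commuting with $P$ has a power $g^m$, with $m\le2^{d-1}$, which commutes with $Q_0$. Let $L\subset Q_0$ be generated by $P$ and the legs of $R_0$. Take the degree zero terms in \eqref{SR} and in the axioms for $R$, as in Lemma \ref{core}. They show that $L$ is a quasi-Hopf subalgebra with $R$-matrix $R_0$.

We claim that $L$ is semisimple. The integral fusion category $\mathcal P$ has a pivotal structure whose dimensions are the ordinary dimensions \cite[\S\S9.5, 9.6]{EGNO}. Let $\delta\in P$ be the corresponding element, and put $\sigma(x)=\delta^{-1}S^2(x)\delta$ for $x\in Q$. The braiding gives a tensor isomorphism from the identity of $\Rep Q$ to the quadruple dual \cite[\S8.10]{EGNO}. Comparing it with $\delta^2$, we obtain a tensor automorphism of $F$. This is a group-like element $g$ which commutes with $P$, and $\sigma^2$ is conjugation by $g$.

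The subalgebra $P[g]$ is a semisimple quasi-Hopf subalgebra in which $g$ is central. So $\Rep P[g]$ is faithfully graded by the characters of $\langle g\rangle$, and the order of $g$ divides $\dim P[g]$. By (F1), it divides $\dim Q$, and hence it is prime to $m$. It follows that $g$ commutes with $Q_0$. Thus $\sigma^2=\id$ on $L$.

Since $\dim L$ is odd, $\Tr(\sigma|_L)\neq0$. The map $x\mapsto\delta\sigma(x)$ is a morphism from the regular module $L$ to its double dual. By the choice of $\delta$, its quantum trace is $\Tr(\sigma|_L)$. So $\k$ is a direct summand of the projective module $L\otimes L^*$. This proves the claim.

By (F4), $X|_L$ is a sum of one-dimensional modules. So $\Rep L$ is a pointed braided fusion category, with a group of odd order. Every quadratic form on such a group comes from a bicharacter, so the associator of $\Rep L$ is a coboundary \cite[\S8.4]{EGNO}. Hence a twist in $L\otimes L$ makes $\phi$ trivial, and it turns $Q$ into a Hopf algebra.
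\end{proof}

\begin{remark}
(1) Some condition on primes is necessary. Sweedler's Hopf algebra is not of the form given in Theorem \ref{main}, and the examples of \cite{Liu} include quasi-Hopf algebras for which the conclusion of Theorem \ref{quasi} fails.

(2) The bound must also grow with $d$. Let $E$ be the Heisenberg group of order $p^3$. The category $\Rep D(\k E)$ is generated by a faithful irreducible representation of $E$ and the conjugacy classes of two generators. So $D(\k E)$ has degree at most $3p$ and dimension $p^6$. It is factorizable, semisimple and noncommutative, and hence is not a twist of a standard Hopf algebra.

(3) We have not determined which groups $\Gamma$ occur in Theorem \ref{main} when $H$ is not factorizable. Our method also needs both the $R$-matrix and the subalgebra $P$, since Lemma \ref{grading} depends on them.
\end{remark}

\begin{problem}
(1) Can $2^{d-1}$ be replaced by a linear function of $d$?

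(2) Does Theorem \ref{quasi} hold with no assumption on the reassociator?

(3) Fix $n$. For all large primes $p$, is the degree of a factorizable Hopf algebra of dimension $p^n$ with no nontrivial proper Hopf quotient bounded in terms of $n$? By Theorem \ref{main}, a positive answer would classify these Hopf algebras up to twist.
\end{problem}

\end{document}
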